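\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[width=16.5cm,height=23cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\KGL}{\mathbf{KGL}}
\newcommand{\KQ}{\mathbf{KQ}}
\newcommand{\KT}{\mathbf{KT}}
\newcommand{\KI}{\mathbf{KI}}
\newcommand{\MZZ}{\mathbf{MZ}}
\newcommand{\SHH}{\mathbf{SH}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\Sq}{\mathsf{Sq}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\f}{\mathsf{f}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\upi}{\underline{\pi}}
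\newcommand{\et}{\text{\rm \'et}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Slices of Witt-theory and \\ the signature of real algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal constant in Mah\'e's theorem on signatures.
For an affine or smooth variety of dimension $d$ over a real closed field, the cokernel of the signature on the Witt group is annihilated by $2^{d}$, and no smaller integer works in general.
If there are no real points, the Witt group is annihilated by $2^{d+1}$, which is Pfister's bound for function fields.
We deduce that on an affine variety of dimension $d\geq 3$ without real points every function is a sum of $2^{d}+1$ squares.
The proofs use the first slice differential of Witt-theory to lift the powers of the fundamental ideal to motivic spectra.
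\end{abstract}
\tableofcontents

\section{Introduction}

Let $R$ be a real closed field and $X$ a variety of dimension $d$ over $R$.
By a variety we mean a separated scheme of finite type, possibly singular.
A quadratic bundle on $X$ has a signature on each semialgebraically connected component of $X(R)$.
This defines a homomorphism on the Witt ring
\begin{equation}
\label{eq:sign}
\sign\colon W(X)\longrightarrow H^{0}(X(R);\ZZ).
\end{equation}
Knebusch \cite{Knebusch} asked whether its image separates the components.
For affine $X$, Mah\'e proved that the cokernel of \eqref{eq:sign} is $2$-primary torsion \cite{Mahe82}, and then that it is annihilated by a power of $2$ depending only on $d$ \cite{Mahe86}.
Here we solve the problem of finding the smallest such power.
It is $2^{d}$.

The model for all bounds of this kind is Pfister's theorem \cite{Pfister}.
If a field $L$ of transcendence degree $d$ over $R$ is not formally real, then $-1$ is a sum of $2^{d}$ squares in $L$, and $2^{d+1}W(L)=0$.
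The known passages from fields to varieties enlarge these constants.
Mah\'e \cite{Mahe86}, \cite{Mahe90} showed that about $2^{d+1}+d$ squares suffice to represent $-1$ on an affine variety without real points.
Jacobson \cite{Jacobson:signature} studied the boundedness of torsion in $W(X)$, answering a question of Karoubi.
The best general bounds for Witt groups known to us are due to Karoubi, Schlichting and Weibel \cite[Theorem 8.6]{KSW:real}.
For $R=\RR$ they show that the kernel and cokernel of Brumfiel's map $W(X)\to KO(X(\RR))$ \cite{Brumfiel}, and hence the cokernel of \eqref{eq:sign}, are annihilated by an explicit power of $2$ growing like $2^{3d/2}$.

More is known for the unramified Witt group of a smooth variety.
There the work of Colliot-Th\'el\`ene and Parimala \cite{CTP} gives the constant $2^{d+1}$ for the cokernel, and this can be lowered to $2^{d}$, see van Hamel \cite{vanHamel} and Lerbet \cite{Lerbet}.
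For recent work on separating components by cohomological invariants see Benoist and Lerbet \cite{BL}.
Unramified classes lift to $W(X)$ when $d\leq 4$, by Balmer and Walter \cite{BW}.
In higher dimensions one has to control the differentials of the Gersten-Witt spectral sequence, and for singular varieties that spectral sequence is not available.
\vspace{0.1in}

Our starting point is the proof of Milnor's conjecture on quadratic forms by R\"ondigs and {\O}stv{\ae}r \cite{RO}.
They compute the slices of the Witt-theory spectrum,
\begin{equation}
\label{eq:slices}
\s_{q}(\KT)\simeq\bigvee_{i\in\ZZ}\Sigma^{2i+q,q}\MZZ/2,
\end{equation}
and find that on the summands with $i$ odd the first differential has multiplication by $\tau\in h^{0,1}$ as a component.
Over a field this cancels everything except mod-$2$ Milnor $K$-theory.
We carry out the same cancellation with motivic spectra in place of groups.
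Moving the odd summands of each slice one step along the slice tower produces spectra $\KI_{q}$, with maps $\f_{q}(\KT)\to\KI_{q}\to\f_{q-1}(\KT)$.
Theorem \ref{thm:KI} identifies their homotopy groups over a field $L$ with the powers of the fundamental ideal:
\begin{equation}
\label{eq:KI}
\upi_{n}\KI_{q}(L)\cong
\begin{cases}
I^{q}(L) & n\equiv 0\bmod 4\\
0 & \text{otherwise.}
\end{cases}
\end{equation}
Pfister's theory now applies to the whole spectrum $\KI_{d+1}(X)$ at once.
Together with a theorem of Bachmann \cite{Bachmann}, it shows that this spectrum splits along the components of $X(R)$.
This is a spectrum-level form of Jacobson's comparison between the sheaves $I^{q}$ and real cohomology \cite{Jacobson:ideal}.
The remaining step from $d+1$ to $d$ is a question about motivic cohomology of weight $d$.
For singular $X$ we also use the slices of hermitian $K$-theory, in order to pass from $\KT$ to actual quadratic bundles.

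\begin{theorem}
\label{thm:signature}
Let $X$ be an affine or smooth variety of dimension at most $d$ over $R$.
Then the cokernel of $\sign\colon W(X)\to H^{0}(X(R);\ZZ)$ is annihilated by $2^{d}$.
For $X=\mathbb{G}_{m}^{d}$ its exponent is exactly $2^{d}$.
\end{theorem}

The same spectra show that Pfister's bound on the exponent of the Witt group holds globally.

\begin{theorem}
\label{thm:exponent}
Let $X$ be a variety of dimension at most $d$ over $R$.
\begin{enumerate}
\item If $X$ is affine or smooth and $X(R)=\emptyset$, then $2^{d+1}W(X)=0$.
\item If $R=\RR$ and $X$ is smooth, then the kernel of $W(X)\to KO(X(\RR))$ is annihilated by $2^{d+1}$.
\end{enumerate}
\end{theorem}

For quasi-projective varieties that are neither affine nor smooth, we prove the bounds in Theorem \ref{thm:signature} and Theorem \ref{thm:exponent}(1) only with the constant $2^{d+2}$; see Proposition \ref{prop:general}.
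In Section \ref{section:squares} we combine Theorem \ref{thm:exponent} for singular affine varieties with a patching argument.
The outcome roughly halves Mah\'e's bound for sums of squares.

\begin{theorem}
\label{thm:squares}
Let $d\geq 3$ and let $\Spec A$ be an affine variety of dimension at most $d$ without $R$-points.
Then the equation $x_{0}^{2}+\dots+x_{2^{d}}^{2}=0$ has a unimodular solution over $A$.
Hence every element of $A$, and in particular $-1$, is a sum of $2^{d}+1$ squares.
\end{theorem}

We do not prove that the constants in the last two theorems are optimal.
Lowering the exponent in Theorem \ref{thm:exponent}, or the number of variables in the equation of Theorem \ref{thm:squares}, would improve Pfister's theorem for fields.
\vspace{0.1in}

Our notation is summarized below.

\begin{tabular}{l|l}
$R$, $L$ & a real closed field, a finitely generated extension of $R$ \\
$\SHH(X)$, $\One$ & stable motivic $\infty$-category of $X$, sphere spectrum \\
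$\f_{q}$, $\s_{q}$ & $q$th effective cover and $q$th slice in $\SHH(R)$ \\
$\KGL$, $\KQ$, $\KT$, $\M$ & algebraic $K$-theory, hermitian $K$-theory, Witt-theory, $\MZZ/2$ \\
$H^{p,q}$, $h^{p,q}$, $k^{M}_{q}$ & integral and mod-$2$ motivic cohomology, mod-$2$ Milnor $K$-theory \\
$\eta$, $\rho$ & the Hopf map $S^{1,1}\to\One$, the map $\One\to S^{1,1}$ given by $-1$ \\
$\E_{q}$, $\E_{\infty}$ & $\Sigma^{q,q}\E$, the colimit of $\E_{0}\to\E_{1}\to\dotsb$ along $\rho$
\end{tabular}

\section{Motivic spectra on real varieties}
\label{section:spectra}

For $\E\in\SHH(R)$ and a variety $p\colon X\to\Spec R$, let $\E(X)$ be the spectrum of maps $\One\to p^{\ast}\E$ in $\SHH(X)$.
The functor $\E\mapsto\E(X)$ is exact and preserves colimits.
The functor $X\mapsto\E(X)$ satisfies cdh descent \cite[Proposition 3.7]{Cisinski}.
Motivic cohomology of singular varieties is understood in this sense, so that $h^{p+q,q}(X)=\pi_{-p}\M_{q}(X)$.

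Let $\upi_{n}\E$ be the Nisnevich sheaf on smooth varieties associated with $Y\mapsto\pi_{n}\E(Y)$.
For connected smooth $Y$ the map from $\upi_{n}\E(Y)$ to the generic stalk $\upi_{n}\E(R(Y))$ is injective \cite{Morel}.

\begin{lemma}
\label{lem:dimension}
Let $X$ be a variety of dimension at most $d$.
\begin{enumerate}
\item If $\upi_{\ast}\E(R(Y))=0$ for every connected smooth $Y$ of dimension at most $d$ admitting a morphism to $X$, then $\E(X)\simeq 0$.
\item If $\upi_{n}\E=0$ for $n<c$, then $\pi_{n}\E(X)=0$ for $n<c-d$.
\item If $\upi_{n}\E=0$ for $n>c$, then $\pi_{n}\E(X)=0$ for $n>c$.
\end{enumerate}
\end{lemma}
\begin{proof}
For smooth $X$ use the descent spectral sequence $H^{s}_{\mathrm{Nis}}(X;\upi_{n}\E)\Rightarrow\pi_{n-s}\E(X)$, which is concentrated in $0\leq s\leq d$.
In general we may assume $X$ is reduced.
Choose a resolution of singularities $X'\to X$ that is an isomorphism outside a closed subset $Z$, where $Z$ and its preimage $Z'$ have smaller dimension than $X$.
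By cdh descent there are exact sequences
\[
\pi_{n+1}\E(Z')\longrightarrow\pi_{n}\E(X)\longrightarrow\pi_{n}\E(X')\oplus\pi_{n}\E(Z).
\]
All three claims follow by induction on the dimension.
\end{proof}

The next result is the main theorem of \cite{Bachmann}.

\begin{theorem}[Bachmann]
\label{thm:bachmann}
The category $\SHH(X)[\rho^{-1}]$ is equivalent to the category of sheaves of spectra on the real spectrum of $X$, compatibly with pullback.
For $X=\Spec\RR$ the equivalence is given by real Betti realization.
\end{theorem}

In particular $\E_{\infty}(X)\simeq 0$ if $X(R)=\emptyset$.
Moreover, each component $V$ of $X(R)$ defines an idempotent endomorphism $e_{V}$ of the unit of $\SHH(X)[\rho^{-1}]$.
It acts on $\pi_{\ast}\E_{\infty}(X)$ naturally in $\E$.
Its pullback to a point $x\in X(R)$ is $1$ if $x\in V$, and $0$ otherwise.

We use Pfister's theory in the following form.
It holds because $I^{d+1}(L(\sqrt{-1}))=0$ by the Tsen-Lang theorem; see \cite{Pfister} and \cite[\S35]{EKM}.

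\begin{theorem}[Pfister, Elman-Lam]
\label{thm:pfister}
If $L$ has transcendence degree at most $d$ over $R$, then $I^{d+1}(L)$ is torsion free and $I^{q+1}(L)=2I^{q}(L)$ for $q\geq d$.
If in addition $L$ is not formally real, then $I^{d+1}(L)=0$ and $-1$ is a sum of $2^{d}$ squares in $L$.
\end{theorem}

\section{Slices and the fundamental ideal}
\label{section:slices}

\subsection{Higher Witt-theory}

For smooth $X$ one has $\pi_{0}\KT(X)=W(X)$.
The group $\upi_{n}\KT(L)$ is $W(L)$ if $n\equiv 0\bmod 4$ and trivial otherwise \cite{Hornbostel}.
Set $\F=\f_{0}(\KT)$.
The equivalence $\eta\colon\KT_{1}\to\KT$ identifies $\f_{q}(\KT)$ with $\F_{q}$, compatibly with the maps in the slice tower \cite[\S2]{RO}.
We quote \cite[Theorems 4.28, 5.3, 6.12]{RO}.
In the last part we also use that $\f_{q}$ commutes with base change from $R$ to $L$ \cite[Theorem 2.5]{RO}.

\begin{theorem}[R\"ondigs-{\O}stv{\ae}r]
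\label{thm:RO}
\
\begin{enumerate}
\item There is an equivalence $\s_{0}(\KT)\simeq\bigvee_{i\in\ZZ}\Sigma^{2i,0}\M$.
\item The differential $\s_{0}(\KT)\to\Sigma^{1,0}\s_{1}(\KT)$ maps the $i$th summand to the summands numbered $i+1$, $i$ and $i-1$ by
\[
\begin{cases}
(\Sq^{3}\Sq^{1},\ \Sq^{2},\ 0) & i\text{ even}\\
(\Sq^{3}\Sq^{1},\ \Sq^{2}+\rho\Sq^{1},\ \tau) & i\text{ odd.}
\end{cases}
\]
\item For $q\geq 0$ and $m\in\ZZ$ the image of $\upi_{4m}\F_{q}(L)\to\upi_{4m}\KT(L)=W(L)$ is $I^{q}(L)$.
\end{enumerate}
\end{theorem}

\subsection{The spectra $\KI_{q}$}

Write $\s_{0}(\KT)=\A\vee\B$, where
\[
\A=\bigvee_{m\in\ZZ}\Sigma^{4m,0}\M,
\qquad
\B=\bigvee_{m\in\ZZ}\Sigma^{4m+2,0}\M.
\]
We define the motivic spectrum $\KI$ by the cofiber sequence
\begin{equation}
\label{eq:def}
\KI_{1}\longrightarrow\F\longrightarrow\A.
\end{equation}
Since $\F_{1}$ is the fiber of $\F\to\A\vee\B$, there is also a cofiber sequence
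\begin{equation}
\label{eq:B}
\F_{1}\longrightarrow\KI_{1}\longrightarrow\B.
\end{equation}
Its connecting map is the restriction to $\B$ of the connecting map $\s_{0}(\KT)\to\Sigma^{1,0}\F_{1}$.
Suspending \eqref{eq:def} and \eqref{eq:B} refines the slice tower to
\begin{equation}
\label{eq:tower}
\dotsb\longrightarrow\F_{q+1}\longrightarrow\KI_{q+1}\longrightarrow\F_{q}\longrightarrow\KI_{q}\longrightarrow\dotsb\longrightarrow\KT.
\end{equation}
Define $\N$ by the cofiber sequence
\begin{equation}
\label{eq:N}
\KI_{1}\longrightarrow\KI\longrightarrow\N.
\end{equation}
The octahedral axiom for $\KI_{1}\to\F\to\KI$ shows that $\N$ is the cofiber of
\[
\theta\colon\Sigma^{-2,-1}\B=\bigvee_{m\in\ZZ}\Sigma^{4m,-1}\M\longrightarrow\bigvee_{m\in\ZZ}\Sigma^{4m,0}\M=\A,
\]
the component of the first slice differential from the odd to the even summands.
By Theorem \ref{thm:RO}(2), $\theta$ maps the $m$th summand to the $m$th by $\tau$, and to the $(m+1)$st by $\Sq^{3}\Sq^{1}$.

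Thus $\theta$ preserves the sums over the indices $\geq m$.
Let $\N^{m}$ be the cofiber of this restriction, and let $\K$ be the cofiber of $\tau\colon\Sigma^{0,-1}\M\to\M$.
We obtain cofiber sequences
\begin{equation}
\label{eq:Nm}
\N^{m+1}\longrightarrow\N^{m}\longrightarrow\Sigma^{4m,0}\K.
\end{equation}
By construction the projection $\Sigma^{4m,0}\M\to\Sigma^{4m,0}\K$ factors through $\N^{m}$.

\begin{lemma}
\label{lem:N}
Let $q\geq 0$.
\begin{enumerate}
\item The only nonzero homotopy sheaf of $\K_{q}$ is $\upi_{0}\K_{q}=k^{M}_{q}$.
\item The map $\Sigma^{q,q}\theta$ is injective on all homotopy sheaves $\upi_{n}$.
The sheaf $\upi_{n}\N_{q}$ is $k^{M}_{q}$ if $n\equiv 0\bmod 4$, and trivial otherwise.
\item The sheaf $\upi_{n}\N^{m}_{q}$ is trivial for $n<4m$ and maps isomorphically to $\upi_{n}\N_{q}$ for $n\geq 4m$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Voevodsky's theorem \cite{Voevodsky}, cf.~\cite[Lemma 6.1]{RO}, the map $\tau\colon h^{j,q-1}(L)\to h^{j,q}(L)$ is bijective for $j\neq q$.
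For $j=q$ its source is trivial and its target is $k^{M}_{q}(L)$.
This proves (1).
On $\upi_{n}$ the map $\Sigma^{q,q}\theta$ is a triangular matrix with finitely many nonzero entries.
Its $m$th diagonal entry is the above map $\tau$ with $j=q+4m-n$.
All diagonal entries are therefore bijective, except for the one with $4m=n$, which is $0\to k^{M}_{q}$.
This proves (2) and (3).
\end{proof}

\begin{theorem}
\label{thm:KI}
For $q\geq 0$ the map $\KI_{q}\to\KT$ identifies $\upi_{n}\KI_{q}(L)$ with $I^{q}(L)\subseteq W(L)$ if $n\equiv 0\bmod 4$.
For all other $n$ the sheaf $\upi_{n}\KI_{q}$ is trivial.
\end{theorem}
\begin{proof}
The map $\F\to\KT$ is an isomorphism on every $\upi_{n}$, because suspension spectra of smooth varieties are effective.
So is $\F\to\KI$, because motivic cohomology of weight $-1$ vanishes.
This proves the case $q=0$.

Assume the statement for $q$.
By \eqref{eq:N} and Lemma \ref{lem:N}(2), $\upi_{n}\KI_{q+1}$ vanishes for $n\equiv 1,2\bmod 4$, and there are exact sequences
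\[
0\longrightarrow\upi_{4m}\KI_{q+1}(L)\longrightarrow I^{q}(L)\overset{\psi}{\longrightarrow}k^{M}_{q}(L)\longrightarrow\upi_{4m-1}\KI_{q+1}(L)\longrightarrow 0.
\]
The connecting map $\upi_{n}\B_{q}\to\upi_{n-1}\F_{q+1}$ of \eqref{eq:B} is injective.
Indeed, its composite with the map to $\upi_{n-1}\A_{q+1}$ is induced by $\Sigma^{q+1,q+1}\theta$.
Hence $\upi_{n}\F_{q+1}\to\upi_{n}\KI_{q+1}$ is surjective, and Theorem \ref{thm:RO}(3) shows that $\ker\psi=I^{q+1}(L)$.

It remains to show that $\psi$ is surjective.
By Milnor's conjecture \cite{OVV}, \cite[Theorem 6.10]{RO}, it induces an injective endomorphism $\overline{\psi}$ of $k^{M}_{q}(L)$, natural in $L$.
The rule $(a_{1},\dots,a_{q})\mapsto\overline{\psi}\{a_{1},\dots,a_{q}\}$ is a mod-$2$ cohomological invariant of $q$ square classes.
By \cite[Part I, Theorem 16.4]{GMS} such invariants form a free $k^{M}_{\ast}(R)$-module on the products $\prod_{i\in S}\{a_{i}\}$, for $S\subseteq\{1,\dots,q\}$.
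Our invariant is nonzero, has degree $q$, and vanishes whenever some $a_{i}=1$.
So it equals $\{a_{1},\dots,a_{q}\}$, and $\overline{\psi}$ is the identity.
\end{proof}

Recall that $\eta\rho=\langle-1\rangle-1$ \cite[Lemma 6.8]{RO}, and that this class equals $-2$ in the Witt ring.
Hence the maps to $\KT$ take $\rho\colon\KI_{q}\to\KI_{q+1}$ to multiplication by $2$, up to a sign that will not matter.

\begin{corollary}
\label{cor:stable}
Let $X$ be a variety of dimension at most $d$, and let $q>d$.
For $\E=\KI$, $\N$ or $\K$, the map $\rho\colon\E_{q}(X)\to\E_{q+1}(X)$ is an equivalence.
Hence so is $\E_{q}(X)\to\E_{\infty}(X)$.
If $X(R)=\emptyset$, then $\KI_{q}(X)\simeq 0$.
\end{corollary}
\begin{proof}
Let $L$ have transcendence degree at most $d$.
By Theorem \ref{thm:pfister} the map $2\colon I^{q}(L)\to I^{q+1}(L)$ is bijective for all $q>d$.
Passing to quotients, so is multiplication by $\{-1\}$ from $k^{M}_{q}(L)$ to $k^{M}_{q+1}(L)$.
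For $\KI$ and $\K$ we now apply Lemma \ref{lem:dimension}(1) to the cofiber of $\rho$.
The case of $\N$ follows from \eqref{eq:N}, and the last claim from Theorem \ref{thm:bachmann}.
\end{proof}

\section{Motivic cohomology of weight $d$}
\label{section:weight}

Corollary \ref{cor:stable} fails for $q=d$.
In this section we prove the two surjectivity statements that replace it.

\subsection{Affine varieties}

\begin{lemma}
\label{lem:affine}
Let $X$ be affine of dimension at most $d$.
The map $h^{d+p,d}(X)\to\pi_{-p}\M_{\infty}(X)$ is surjective for $p=0$ and bijective for $p>0$.
\end{lemma}
\begin{proof}
Let $\M^{\et}=\M[\tau^{-1}]$.
Then $\pi_{-p}\M^{\et}_{q}(X)=H^{p+q}_{\et}(X;\ZZ/2)$, and $\rho$ acts by cup product with the class of $-1$.
For smooth varieties this follows from \cite{Voevodsky}.
It extends to all varieties because both theories satisfy cdh descent.

The cofiber of $\M_{q}\to\M^{\et}_{q}$ is a colimit of iterated extensions of the spectra $\Sigma^{-j,0}\K_{q+j}$ with $j\geq 1$.
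For $q\geq d$, Corollary \ref{cor:stable} shows that $\rho$ is an equivalence on their values at $X$.
So $\rho\colon\M_{q}(X)\to\M_{q+1}(X)$ has the same cofiber as $\rho\colon\M^{\et}_{q}(X)\to\M^{\et}_{q+1}(X)$.
By the transfer sequence of the double cover $X_{R(\sqrt{-1})}\to X$, the group $\pi_{-p}$ of this cofiber is
\[
H^{p+q+1}_{\et}(X_{R(\sqrt{-1})};\ZZ/2).
\]
Artin's vanishing theorem for affine varieties shows that it is trivial when $p+q\geq d$.
Thus, for all $q\geq d$, the map $\rho\colon\pi_{-p}\M_{q}(X)\to\pi_{-p}\M_{q+1}(X)$ is surjective for $p\geq 0$ and injective for $p>0$.
\end{proof}

\subsection{Smooth varieties}

The next lemma uses equivariant pushforward from the real locus, an idea we take from van Hamel \cite{vanHamel}; see also \cite{Lerbet}.

\begin{lemma}
\label{lem:smooth}
Let $X$ be smooth and connected of dimension $d$.
For every $p\geq 0$ the composite
\[
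h^{d+p,d}(X)\longrightarrow\pi_{-p}\K_{d}(X)\overset{\rho}{\longrightarrow}\pi_{-p}\K_{d+1}(X)
\]
is surjective.
\end{lemma}
\begin{proof}
Let $\mathcal{C}$ be the derived pushforward of $\ZZ/2$ from the \'etale to the Zariski site of $X$, with cohomology sheaves $\mathcal{H}^{j}$.
By \cite{Voevodsky},
\[
h^{n,q}(X)=H^{n}(X;\tau_{\leq q}\mathcal{C}),
\qquad
\pi_{-p}\K_{q}(X)=H^{p}(X;\mathcal{H}^{q}).
\]
Put $\overline{R}=R(\sqrt{-1})$.
The \'etale cohomology of a variety $U$ is the equivariant semialgebraic cohomology of $U(\overline{R})$; see \cite[\S1]{BeW} for this formalism.
Restriction to the fixed points maps it to $H^{\ast}(U(R);\ZZ/2)[\rho]$.
The direct image along $\iota\colon X(R)\to X$ is exact \cite[\S19]{Scheiderer}, so restriction defines a morphism
\[
r\colon\mathcal{C}\longrightarrow\bigoplus_{j\geq 0}(\iota_{\ast}\ZZ/2)[-j]\cdot\rho^{j}.
\]
It commutes with $\rho$ and is an isomorphism on $\mathcal{H}^{j}$ for $j>d$ \cite{CTP}, \cite[\S19]{Scheiderer}.
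In particular the target of our composite is $H^{p}(X(R);\ZZ/2)$.

Let $x\in H^{p}(X(R);\ZZ/2)$.
The submanifold $X(R)\subset X(\overline{R})$ has codimension $d$, and its normal bundle is its tangent bundle twisted by the sign character.
The equivariant Gysin image $y\in H^{p+d}(X;\mathcal{C})$ of $x$ therefore satisfies
\[
r(y)=x\,(\rho^{d}+w_{1}\rho^{d-1}+\dots+w_{d}),
\]
where the $w_{i}$ are the Stiefel-Whitney classes of $X(R)$.
No power $\rho^{j}$ with $j>d$ occurs, so $y$ vanishes in $H^{p+d}(X;\tau_{>d}\mathcal{C})$.
It thus lifts to $h^{d+p,d}(X)$.
Our composite sends this lift to the coefficient of $\rho^{d}$ in $r(y)$, which is $x$.
\end{proof}

\begin{proposition}
\label{prop:smooth}
If $X$ is smooth and connected of dimension $d$, then $\pi_{0}\KI_{d}(X)\to\pi_{0}\KI_{\infty}(X)$ is surjective.
\end{proposition}
\begin{proof}
Compare the $(d,d)$-suspension of \eqref{eq:N} with its $\rho$-localization.
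By Corollary \ref{cor:stable} the map on fibers is an equivalence at $X$.
So $\KI_{d}(X)$ is the homotopy pullback of
\[
\KI_{\infty}(X)\longrightarrow\N_{\infty}(X)\longleftarrow\N_{d}(X).
\]
Since $\N_{\infty}(X)\simeq\N_{d+1}(X)$, it suffices to show that $\rho\colon\pi_{0}\N_{d}(X)\to\pi_{0}\N_{d+1}(X)$ is surjective.
Lemmas \ref{lem:N}(3) and \ref{lem:dimension}(3) show that $\pi_{0}\N^{0}_{d+1}(X)\to\pi_{0}\N_{d+1}(X)$ is surjective.
We finish by proving that $\rho\colon\pi_{0}\N^{m}_{d}(X)\to\pi_{0}\N^{m}_{d+1}(X)$ is surjective for all $m\geq 0$, by descending induction on $m$.

For $4m>d$ the target vanishes by Lemma \ref{lem:dimension}(2).
In general let $\nu\in\pi_{0}\N^{m}_{d+1}(X)$.
By Lemma \ref{lem:smooth} its image in $\pi_{-4m}\K_{d+1}(X)$ comes from a class in $h^{d+4m,d}(X)$.
Let $a$ be the image of that class in $\pi_{0}\N^{m}_{d}(X)$.
By \eqref{eq:Nm} the difference $\nu-\rho a$ lifts to $\pi_{0}\N^{m+1}_{d+1}(X)$, where the induction hypothesis applies.
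\end{proof}

\section{Hermitian $K$-theory of singular varieties}
\label{section:hermitian}

For singular $X$ the group $\pi_{0}\KT(X)$ need not be $W(X)$.
We compare the two by way of $\KQ$.

\subsection{Effective covers}

Let $f\colon\KQ\to\KGL$ and $h\colon\KGL\to\KQ$ be the forgetful and hyperbolic maps.
Recall that $\KT=\KQ[\eta^{-1}]$.
By Levine's description of the slice tower \cite{Levine}, we have $\s_{q}(\KGL)\simeq\Sigma^{2q,q}\MZZ$, and $\upi_{n}\f_{q}(\KGL)=0$ for $n<q$ when $q\geq 0$.
The following statements are \cite[Theorem 3.4, Lemma 3.6, Propositions 4.4, 4.19, 4.29]{RO}.

\begin{theorem}[R\"ondigs-{\O}stv{\ae}r]
\label{thm:wood}
\
\begin{enumerate}
\item There is a cofiber sequence $\KGL\overset{h}{\to}\KQ\overset{\eta}{\to}\KQ_{-1}$, and $hf=1+\langle-1\rangle$.
\item If $q$ is odd, then $\s_{q}(fh)=0$ and $\s_{q}(f)$ factors through $\Sigma^{2q-1,q}\M$.
\item If $q$ is even, then $\s_{q}(fh)=2$, and the mod-$2$ reduction of $\s_{q}(f)$ is the composite of $\s_{q}(\KQ)\to\s_{q}(\KT)$ with the projection onto $\Sigma^{2q,q}\M$.
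\end{enumerate}
\end{theorem}

Since $\langle-1\rangle$ acts as the identity on $\KGL$, part (1) implies $hfh=2h$.

\begin{lemma}
\label{lem:lift}
Let $X$ be a variety of dimension at most $q$.
Then $\pi_{0}\f_{q}(\KGL)(X)\cong H^{2q,q}(X)$, and this group is trivial if $\dim X<q$.
There is an exact sequence
\[
H^{2q,q}(X)\overset{h}{\longrightarrow}\pi_{0}\f_{q}(\KQ)(X)\longrightarrow\pi_{0}\F_{q}(X)\longrightarrow 0.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:dimension}(2) we have $\pi_{n}\f_{r}(\KGL)(X)=0$ for $n<r-\dim X$.
Taking $r=q$ and $r=q+1$ gives the first two claims.
By Theorem \ref{thm:wood}(1) and Bott periodicity, the fiber of $\eta\colon\KQ_{-j}\to\KQ_{-j-1}$ is $\Sigma^{j,0}\KGL$.
Hence
\[
\pi_{0}\f_{q}(\KQ_{-j})(X)\longrightarrow\pi_{0}\f_{q}(\KQ_{-j-1})(X)
\]
is bijective for $j\geq 1$.
For $j=0$ it is surjective, and its kernel is the image of $h$.
Since $\f_{q}$ preserves colimits, the result follows.
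\end{proof}

\subsection{Grothendieck-Witt groups}

Let $X$ be quasi-projective.
Let $\mathbb{K}(X)$ and $\mathbb{G}W(X)$ be the nonconnective $K$-theory and Karoubi-Grothendieck-Witt spectra \cite[\S\S8--9]{Schlichting}.
The group $\pi_{0}\mathbb{G}W(X)$ is the Grothendieck-Witt group $GW(X)$ of quadratic bundles, and $W(X)=GW(X)/h(K_{0}(X))$.
We need three known facts.
\begin{enumerate}
\item[(a)] The spectra $\KGL(X)$ and $\KQ(X)$ are the realizations of $\mathbb{K}(X\times\Delta^{\bullet})$ and $\mathbb{G}W(X\times\Delta^{\bullet})$ \cite{Cisinski}, \cite{Carmody}, \cite{CHN}.
\item[(b)] The hyperbolic map induces a cofiber sequence $\mathbb{K}(X)_{hC_{2}}\to\mathbb{G}W(X)\to\mathbb{L}(X)$ \cite[\S8]{Schlichting}, and the stabilized $L$-theory $\mathbb{L}$ is homotopy invariant \cite{KSW:singular}.
\item[(c)] The map $\mathbb{K}(X)\to\KGL(X)$ is an equivalence with finite coefficients, since $X$ has characteristic zero \cite{Weibel}.
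\end{enumerate}

\begin{lemma}
\label{lem:comparison}
Let $X$ be a quasi-projective variety.
\begin{enumerate}
\item Every torsion class in $\pi_{0}\KGL(X)$ comes from $K_{0}(X)$.
\item If $\beta\in\pi_{0}\KQ(X)$ and $f(\beta)$ is torsion, then $\beta$ comes from $GW(X)$.
\item Every element in the kernel of $GW(X)\to\pi_{0}\KQ(X)$ is trivial in $W(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi$ and $\Psi$ be the fibers of $\mathbb{K}(X)\to\KGL(X)$ and $\mathbb{G}W(X)\to\KQ(X)$.
By (c) the groups $\pi_{n}\Phi$ are $\QQ$-vector spaces.
So the boundary map to $\pi_{-1}\Phi$ kills torsion, which proves (1).
By (a) and (b), $\Psi\simeq\Phi_{hC_{2}}$, whence $\pi_{n}\Psi=(\pi_{n}\Phi)_{C_{2}}$.
Thus $h\colon\pi_{n}\Phi\to\pi_{n}\Psi$ is surjective, which for $n=0$ proves (3).
The map $f\colon\pi_{n}\Psi\to\pi_{n}\Phi$ is the norm map for $C_{2}$, so it is injective.
For $n=-1$ this shows that the boundary of $\beta$ vanishes, which proves (2).
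\end{proof}

\section{Signatures and exponents}
\label{section:signatures}

Let $V$ be a component of $X(R)$, with characteristic function $1_{V}$.
These functions generate $H^{0}(X(R);\ZZ)$.
The unit $1\in W(R)=\pi_{0}\F(R)$ gives a class in $\pi_{0}\F_{\infty}(X)$, and we set
\[
\xi_{V}=e_{V}\cdot 1\in\pi_{0}\F_{\infty}(X).
\]
Its image in $\pi_{0}\KI_{\infty}(X)$ is also denoted by $\xi_{V}$.
A class in $\pi_{0}\KT(X)$ has a signature at each $x\in X(R)$, namely its pullback to $\pi_{0}\KT(R)=\ZZ$.
This agrees with the usual signature on classes coming from $GW(X)$.

\begin{lemma}
\label{lem:value}
If $q\geq 0$ and $\alpha\in\pi_{0}\KI_{q}(X)$ maps to $\xi_{V}$, then the image of $\alpha$ in $\pi_{0}\KT(X)$ has signature $\pm 2^{q}1_{V}$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:KI}, $\pi_{0}\KI_{q}(R)=2^{q}\ZZ$ and $\rho$ acts as $\pm 2$.
So $\pi_{0}\KI_{q}(R)\to\pi_{0}\KI_{\infty}(R)$ is bijective.
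The pullback of $\alpha$ to $x\in X(R)$ is therefore $\rho^{q}\cdot 1=\pm 2^{q}$ if $x\in V$, and zero otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signature}]
If $X$ is smooth, we may treat its connected components separately.
Since $\pi_{0}\KT(X)=W(X)$, the bound follows from Proposition \ref{prop:smooth} and Lemma \ref{lem:value}.

Let $X$ be affine.
The case $d=0$ is clear, so assume $d\geq 1$.
By \eqref{eq:def} and Corollary \ref{cor:stable} the square
\[
\begin{array}{ccc}
\F_{d}(X) & \longrightarrow & \A_{d}(X)\\
\downarrow & & \downarrow\\
\F_{\infty}(X) & \longrightarrow & \A_{\infty}(X)
\end{array}
\]
is a homotopy pullback.
Since $h^{2i,0}(R)=0$ for $i\neq 0$, the image of the unit in $\pi_{0}\s_{0}(\KT)(R)$ lies in the summand with $i=0$.
By naturality of $e_{V}$, the same holds for the image of $\xi_{V}$ in $\pi_{0}\s_{0}(\KT)_{\infty}(X)$.
In particular the image of $\xi_{V}$ in $\pi_{0}\A_{\infty}(X)$ lies in $\pi_{0}\M_{\infty}(X)$.
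It lifts to $\pi_{0}\A_{d}(X)$ by Lemma \ref{lem:affine}.
Hence $\xi_{V}$ lifts to some $\alpha\in\pi_{0}\F_{d}(X)$.
By Lemma \ref{lem:value}, $\alpha$ has signature $\pm 2^{d}1_{V}$.

Use Lemma \ref{lem:lift} to lift $\alpha$ to $\beta\in\pi_{0}\f_{d}(\KQ)(X)$, and let $u=f(\beta)\in H^{2d,d}(X)$.
We claim that $\beta$ can be chosen so that $u$ is torsion.
If $d$ is odd, then $2u=0$ by Theorem \ref{thm:wood}(2).
If $d$ is even, Theorem \ref{thm:wood}(3) identifies the reduction $\overline{u}\in h^{2d,d}(X)$ with the slice component of $\alpha$ numbered $i=d/2$.
Since $i\neq 0$, this component vanishes after inverting $\rho$.
By the injectivity in Lemma \ref{lem:affine} we get $\overline{u}=0$, so $u=2w$ for some $w$.
Then $\beta-h(w)$ is another lift of $\alpha$, and $f(\beta-h(w))=0$.
This proves the claim.
By Lemma \ref{lem:comparison}(2) the image of $\beta$ in $\pi_{0}\KQ(X)$ comes from a class in $GW(X)$, whose signature is $\pm 2^{d}1_{V}$.

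Finally let $X=\mathbb{G}_{m}^{d}$, with coordinates $t_{1},\dots,t_{d}$.
The field $R((t_{1}))\dotsb((t_{d}))$ has $2^{d}$ orderings, one for each component of $X(R)$.
Its Witt group is generated by the forms $\langle\prod_{i\in S}t_{i}\rangle$.
For each generator the sum of the signatures over all orderings is $0$ or $2^{d}$.
So $n1_{V}$ can be a signature only if $2^{d}$ divides $n$.
\end{proof}

For $q\geq 0$ put $x_{q}=(\langle-1\rangle-1)^{q}\in GW(R)$.
Its Witt class is $(-2)^{q}$.
As a map $\One\to\KQ$ it equals $\eta^{q}\rho^{q}$, so it factors through $S^{q,q}$ and lifts to $\f_{q}(\KQ)$.
Fix such a lift.
Suppose $X(R)=\emptyset$ and $q>\dim X$.
Then $\KI_{q}(X)\simeq 0$ by Corollary \ref{cor:stable}, and \eqref{eq:tower} shows that
\begin{equation}
\label{eq:vanishing}
x_{q}\longmapsto 0\in\pi_{0}\F_{q-1}(X).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
(1) We have to show that $x_{d+1}$ is trivial in $W(X)$.
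For smooth $X$ this follows from \eqref{eq:vanishing}.
Let $X$ be affine.
If $d=0$, then $-1$ is a square on $X$ and we are done, so assume $d\geq 1$.
By \eqref{eq:vanishing} and Lemma \ref{lem:lift}, the image of $x_{d+1}$ in $\pi_{0}\f_{d}(\KQ)(X)$ is $h(z)$ for some $z\in H^{2d,d}(X)$.

We may take $z$ to be torsion.
If $d$ is even, then $2z=fh(z)=0$, because $x_{d+1}$ comes from $\f_{d+1}(\KQ)$ and so vanishes in the $d$th slice.
Suppose $d$ is odd.
Lemma \ref{lem:affine} and Theorem \ref{thm:bachmann} give $h^{2d,d}(X)=0$, so $z=2z'$ for some $z'$.
Then $h(z)=hfh(z')=0$ by Theorem \ref{thm:wood}(2), and we may replace $z$ by $0$.

By Lemma \ref{lem:comparison}(1) the image of $z$ in $\pi_{0}\KGL(X)$ lifts to some $\widetilde{z}\in K_{0}(X)$.
Now $x_{d+1}-h(\widetilde{z})$ lies in the kernel of $GW(X)\to\pi_{0}\KQ(X)$.
It is trivial in $W(X)$ by Lemma \ref{lem:comparison}(3), and hence so is $x_{d+1}$.

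(2) By (1) we may assume that $X$ is connected and has a real point.
A quadratic bundle $\mathcal{V}$ splits over $X(\RR)$ into a positive and a negative definite part.
Brumfiel's map sends its class $\alpha$ to $[\mathcal{V}_{+}]-[\mathcal{V}_{-}]$.
Suppose this difference is zero.
After adding hyperbolic planes to $\mathcal{V}$, there is an isomorphism $\mathcal{V}_{+}\cong\mathcal{V}_{-}$, which we may choose to reverse the sign of the form.
Let $Y\to X$ be the smooth variety of Lagrangians in $\mathcal{V}$.
The graph of our isomorphism is a continuous section of $Y(\RR)\to X(\RR)$.

By Theorem \ref{thm:bachmann}, $\pi_{0}\KI_{\infty}(-)$ is a generalized cohomology group of the space of real points.
So $\pi_{0}\KI_{\infty}(X)\to\pi_{0}\KI_{\infty}(Y)$ is injective.
By Theorem \ref{thm:KI} we have $W=\pi_{0}\KI$ on smooth varieties, and $\alpha$ vanishes on $Y$.
Thus $\alpha$ vanishes in $\pi_{0}\KI_{\infty}(X)$.
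Corollary \ref{cor:stable} gives $\rho^{d+1}\alpha=0$ in $\pi_{0}\KI_{d+1}(X)$.
Mapping to $\KT$, we find $2^{d+1}\alpha=0$.
\end{proof}

\begin{proposition}
\label{prop:general}
Let $X$ be any quasi-projective variety of dimension at most $d$.
The cokernel of \eqref{eq:sign} is annihilated by $2^{d+2}$.
If $X(R)=\emptyset$, then $2^{d+2}W(X)=0$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:lift} we have $\pi_{0}\f_{d+1}(\KQ)(X)\cong\pi_{0}\F_{d+1}(X)$, and $f$ vanishes on this group.
By Corollary \ref{cor:stable}, $\xi_{V}$ lifts to $\pi_{0}\KI_{d+2}(X)$.
Mapping this lift to $\pi_{0}\F_{d+1}(X)$, we obtain a class in $\pi_{0}\KQ(X)$ that is killed by $f$ and has signature $\pm 2^{d+2}1_{V}$.
It comes from $GW(X)$ by Lemma \ref{lem:comparison}(2).
If $X(R)=\emptyset$, then $x_{d+2}$ vanishes in $\pi_{0}\KQ(X)$ by \eqref{eq:vanishing}, and Lemma \ref{lem:comparison}(3) applies.
\end{proof}

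\section{Sums of squares}
\label{section:squares}

In this section we turn Theorem \ref{thm:exponent} into a statement about individual forms.
The general position and patching arguments follow the pattern of Roy's cancellation theorem \cite{Roy} and Ojanguren's splitting theorem \cite{Ojanguren}.
The new input is the value $2^{d+1}$ for singular affine varieties.

For a finitely generated projective module $P$, let $\mathbb{H}(P)$ be $P\oplus P^{\ast}$ with the quadratic form $(x,\varphi)\mapsto\varphi(x)$.
We write $n\langle 1\rangle$ for the sum of $n$ squares.

\begin{proposition}
\label{prop:hyperbolic}
Let $\Spec A$ be an affine variety of dimension at most $e$ without $R$-points.
Then $2^{e+1}\langle 1\rangle\cong\mathbb{H}(P)$ for a projective $A$-module $P$ of rank $2^{e}$.
\end{proposition}
\begin{proof}
By Theorem \ref{thm:exponent} the form becomes hyperbolic after adding some number of hyperbolic planes.
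We remove these one at a time.
Since $2^{e}>e$, it suffices to prove the following: if $Q\perp\mathbb{H}(A)\cong\mathbb{H}(P)$ and $P$ has rank at least $e+2$, then $Q$ is hyperbolic.

Let $y=(x,\varphi)\in\mathbb{H}(P)$ correspond to an isotropic basis vector of $\mathbb{H}(A)$, so that $Q\cong y^{\perp}/Ay$.
Every alternating map $S\colon P^{\ast}\to P$ gives an isometry $(x,\varphi)\mapsto(x+S\varphi,\varphi)$.
By Corollary \ref{cor:position}(1) we may therefore assume that $x$ is unimodular.
Then $P^{\ast}\cap y^{\perp}$ is a direct summand of corank one in $P^{\ast}$, and $y$ lies in no fiber of $P^{\ast}$.
So $P^{\ast}\cap y^{\perp}$ maps isomorphically onto a Lagrangian of $y^{\perp}/Ay$.
Since $2$ is invertible, $Q$ is hyperbolic.
\end{proof}

We use a special case of \cite[Theorem 1]{PS}.

\begin{theorem}[Petrov-Stavrova]
\label{thm:PS}
Let $Q$ be a quadratic space of odd rank at least $5$ over a commutative ring $\Lambda$ containing $\frac{1}{2}$, and assume that $SO(Q)$ is Zariski locally split.
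Choose two opposite parabolic subgroups of $SO(Q)$ that are proper subgroups in every fiber.
The subgroup $E(Q)$ generated by the $\Lambda$-points of their unipotent radicals does not depend on this choice.
\end{theorem}

\begin{lemma}
\label{lem:transitive}
Let $\Lambda$ be a noetherian $\QQ$-algebra of dimension at most $e$, and let $P=\Lambda\oplus P_{0}$ be projective of rank at least $e+2$.
Put $Q=\mathbb{H}(P)\perp\langle 1\rangle$.
Then $E(Q)$ acts transitively on the unimodular isotropic vectors of $Q$.
\end{lemma}
\begin{proof}
Let $y=(x,\varphi,t)$ be unimodular with $\varphi(x)+t^{2}=0$.
Then $(x,\varphi)$ is unimodular.
The isometries $(x,\varphi,t)\mapsto(x+S\varphi,\varphi,t)$ with $S$ alternating lie in the unipotent radical of the stabilizer of $P$.
By Corollary \ref{cor:position}(1) we may assume that $x$ is unimodular.
Choose $\psi_{0}\in P^{\ast}$ with $\psi_{0}(x)=1$.

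The unipotent radical of the stabilizer of $P^{\ast}$ contains the isometries
\[
(x,\varphi,t)\mapsto\bigl(x,\ \varphi-(2t+\psi(x))\psi,\ t+\psi(x)\bigr)
\quad\text{and}\quad
(x,\varphi,t)\mapsto(x,\varphi+Tx,t),
\]
where $\psi\in P^{\ast}$ and $T\colon P\to P^{\ast}$ is alternating.
Taking $\psi=-t\psi_{0}$ we arrange that $t=0$, and hence $\varphi(x)=0$.
Taking $T(x')=\varphi(x')\psi_{0}-\psi_{0}(x')\varphi$ we then arrange that $y=(x,0,0)$.

Write $x=(a,x_{0})\in\Lambda\oplus P_{0}$.
For $v\in P_{0}$ and $\lambda\in P_{0}^{\ast}$ consider the transvections
\[
(a,x_{0})\mapsto(a,x_{0}+av),
\qquad
(a,x_{0})\mapsto(a+\lambda(x_{0}),x_{0}).
\]
The induced isometries of $Q$ lie in the unipotent radicals of the stabilizers of the two coordinate lines in $\mathbb{H}(\Lambda)\subset\mathbb{H}(P)$.
So they belong to $E(Q)$.
By Corollary \ref{cor:position}(2) a transvection of the first kind makes $x_{0}$ unimodular.
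One of the second kind then makes $a=1$, and one of the first kind makes $x_{0}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:squares}]
Put $n=2^{d}+1$ and $Q=n\langle 1\rangle$.
The scheme of nonzero isotropic vectors of $Q$ is smooth, so its points lift along nilpotent ideals.
We may thus assume that $A$ is reduced.
By the Artin-Lang theorem none of the generic residue fields of $A$ is formally real.
Theorem \ref{thm:pfister} provides a nonzerodivisor $g\in A$ and a unimodular isotropic vector $y_{1}\in A[1/g]^{n}$.
If $g$ is a unit there is nothing more to find.

Otherwise let $\widehat{A}$ be the $g$-adic completion of $A$, and set $\Lambda=\widehat{A}[1/g]$.
Then $g$ is a nonzerodivisor in $\widehat{A}$, and
\begin{equation}
\label{eq:patch}
A=A[1/g]\times_{\Lambda}\widehat{A}.
\end{equation}
The ring $\widehat{A}$ is noetherian of dimension at most $d$, and each of its maximal ideals contains $g$.
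Hence $\dim\Lambda\leq d-1$.
Also $\dim A/g\leq d-1$.

By Proposition \ref{prop:hyperbolic} the form $2^{d}\langle 1\rangle$ is hyperbolic over $A/g$, on a module of rank $2^{d-1}$.
This module has a unimodular element by Lemma \ref{lem:position}.
Projective modules, unimodular elements and isometries of quadratic spaces lift from $A/g$ to $\widehat{A}$.
So over $\widehat{A}$ we have
\[
Q\cong\mathbb{H}(P)\perp\langle 1\rangle,
\qquad
P=\widehat{A}\oplus P_{0},
\qquad
\operatorname{rank}P=2^{d-1}.
\]
In particular there is a unimodular isotropic vector $y_{2}\in\widehat{A}^{n}$.
Since $d\geq 3$ we have $2^{d-1}\geq(d-1)+2$.
Lemma \ref{lem:transitive} gives $\gamma\in E(Q_{\Lambda})$ with $\gamma y_{1}=y_{2}$.

Complete $y_{1}$ to a hyperbolic pair $(y_{1},y_{1}')$ over $A[1/g]$, with orthogonal complement $Q'$.
The stabilizers of the lines through $y_{1}$ and $y_{1}'$ are opposite parabolic subgroups defined over $A[1/g]$.
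Their unipotent radicals are isomorphic to the vector group of $Q'$.
By Theorem \ref{thm:PS}, $\gamma$ is a finite product of $\Lambda$-points of these two vector groups.

Give $\Lambda$ the ring topology in which the sets $g^{k}\widehat{A}$ form a basis of neighborhoods of zero.
The image of $A[1/g]$ is dense, so the image of $Q'$ is dense in $Q'\otimes\Lambda$.
Approximating each factor of $\gamma$, we find $\gamma_{2}\in SO(Q)(A[1/g])$ such that $\gamma_{1}=\gamma\gamma_{2}^{-1}$ has entries in the open subring $\widehat{A}$.
The same then holds for $\gamma_{1}^{-1}$, which is the transpose of $\gamma_{1}$.
In $\Lambda^{n}$ we have
\[
\gamma_{2}y_{1}=\gamma_{1}^{-1}y_{2}.
\]
By \eqref{eq:patch} the two sides come from a single vector $y\in A^{n}$.
It is isotropic.
It is unimodular over $A[1/g]$ and over $A/g$, hence over $A$.

A unimodular isotropic vector lies in a hyperbolic plane, and a hyperbolic plane represents every element of $A$.
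\end{proof}

Theorem \ref{thm:squares} gives a version of Pfister's quantitative solution of Hilbert's 17th problem in which the denominator has no real zeros.

\begin{corollary}
Let $d\geq 3$ and let $X=\Spec A$ be an affine variety of dimension at most $d$.
If $c\in A$ is strictly positive on $X(R)$, then there are $a_{i},b_{i}\in A$ with
\[
c\,(b_{0}^{2}+\dots+b_{2^{d}}^{2})=1+a_{0}^{2}+\dots+a_{2^{d}}^{2}.
\]
\end{corollary}
\begin{proof}
The algebra $A[T]/(T^{2}+c)$ has dimension at most $d$ and no $R$-points.
Write $-1=\sum_{i=0}^{2^{d}}(a_{i}+b_{i}T)^{2}$ in this algebra and compare the coefficients of $1$.
\end{proof}

\appendix
\section{General position}

We include a proof of the standard general position lemma in the form used above.
Let $\Lambda$ be a noetherian $\QQ$-algebra of dimension at most $e$, and let $P$ be a finitely generated projective $\Lambda$-module.

\begin{lemma}
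\label{lem:position}
Let $x\in P$ and let $P'\subseteq P$ be a submodule.
Suppose that for each prime $\mathfrak{p}$ the image of $P'$ in $P\otimes\kappa(\mathfrak{p})$ either has dimension greater than $e$ or does not contain $x$.
Then $x+v$ is unimodular for some $v\in P'$.
\end{lemma}
\begin{proof}
Let $v_{1},\dots,v_{r}$ generate $P'$, and let $Z\subseteq\mathbb{A}^{r}_{\Lambda}$ be the closed subscheme defined by $x+\sum c_{i}v_{i}=0$.
Its fibers over $\Spec\Lambda$ are empty or of dimension at most $r-e-1$.
Hence $\dim Z\leq r-1$.
For all but finitely many $\gamma\in\QQ$, no irreducible component of $Z$ lies in the hyperplane $c_{r}=\gamma$.
Intersecting with such a hyperplane lowers the dimension.
After $r$ steps we have a point $(\gamma_{1},\dots,\gamma_{r})\in\QQ^{r}$ over which $Z$ is empty.
Take $v=\sum\gamma_{i}v_{i}$.
\end{proof}

\begin{corollary}
\label{cor:position}
\
\begin{enumerate}
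\item If $P$ has rank at least $e+2$ and $(x,\varphi)\in P\oplus P^{\ast}$ is unimodular, then $x+S\varphi$ is unimodular for some alternating $S\colon P^{\ast}\to P$.
\item If $P$ has rank at least $e+1$ and $(a,x)\in\Lambda\oplus P$ is unimodular, then $x+av$ is unimodular for some $v\in P$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1) let $P'$ consist of the elements $S\varphi$.
In a fiber where $\varphi\neq 0$, the image of $P'$ is the hyperplane $\ker\varphi$.
In a fiber where $\varphi=0$, the image is zero and $x\neq 0$.
For (2) take $P'=aP$.
\end{proof}

\end{document}
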